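# Wigner–Dyson Statistics from Polylogarithmically Many Gaussian Parameters

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove bulk universality for $N\times N$ Gaussian series $H=\sum_a g_aA_a$ under two deterministic conditions on the coefficients: a spectral gap and a bound on crossings. Both can be met with only $\mathrm{polylog}(N)$ terms. As an application, a sum of $n^C$ random Pauli strings on $n$ qubits with i.i.d. Gaussian couplings has GUE statistics on the scale $2^{-n}$ of its level spacing. Wigner–Dyson statistics also follow for sparse SYK models of high order and for a central spin model. The proof descends through the spectral scales, reusing the same few directions of noise at each scale.

## 1. Introduction

### 1.1. Preface

This article concerns the amount of randomness needed to produce Wigner–Dyson statistics. Bulk universality is known for Wigner matrices [ESY11, TV11, Agg19] and for sparse random graphs [HK26, BH26, HHW26, OAI26]. Himwich [Him26] showed that the Gaussian perturbation used to prove it can be confined to polylogarithmically many rows and columns. In all of these results, an $N\times N$ matrix is built from at least of order $N$ random choices.

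The many-body systems that motivated Wigner's conjecture are much less random. A Hamiltonian on $n$ particles has dimension $N=e^{\Theta(n)}$ but only $\mathrm{poly}(n)$ couplings. There is substantial numerical evidence that such models have random matrix statistics, for instance for the Sachdev–Ye–Kitaev (SYK) model and its sparse versions [YLX17, GJRV20, OGP24].

The rigorous results that we know for these models concern scales far above the level spacing. The global density was found in [ES14, FTW19]. Chen, Dalzell, Berta, Brandão and Tropp [CDBBT23] compared sums of polynomially many random Pauli strings with the GUE on inverse polynomial scales. Benigni and Cipolloni [BC26] proved a mesoscopic local law for the SYK model. Here we reach the level spacing for a class of models with polynomially many couplings.

### 1.2. Gaussian Series, Eigenvalue Processes

**Definition 1.1** (Gaussian Series). Let $A_1,\dots,A_m$ be deterministic Hermitian $N\times N$ matrices with $\sum_aA_a^2=1$. Their Gaussian series is $H=\sum_ag_aA_a$, with i.i.d. standard real Gaussian $g_a$. Its *crossing norm* is the operator norm of an $m\times m$ block matrix,
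$$\chi:=\big\|(A_{a'}A_a)_{a,a'=1}^m\big\|.$$

The order of the factors matters. We have $\chi=1$ for commuting coefficients and $\chi=1/N$ for the GUE.

**Definition 1.2** (Symmetry Class, Gap). Set
$$S^-=\sum_aA_a\otimes A_a^{\mathsf T},\qquad S^+=\sum_aA_a\otimes A_a .$$
These are Hermitian contractions. Let $P^-$ be the projection onto $\sum_ie_i\otimes e_i$, a fixed vector of $S^-$. For $\beta=1$ we require the $A_a$ to be real and put $P^+=P^-$. For $\beta=2$ we put $P^+=0$. The series has *class $\beta$ and gap $\delta$* if $S^\pm-P^\pm\le1-\delta$ for both signs.

The condition on $S^-$ is a weak form of quantum expansion [Has07]. For $\beta=2$, the condition on $S^+$ excludes a hidden time reversal symmetry.

**Definition 1.3** (Local Eigenvalue Process). Let $\rho_{sc}$ be the semicircle density on $[-2,2]$ and $m_{sc}$ its Stieltjes transform. If $\lambda_1\le\dots\le\lambda_N$ are the eigenvalues of $H$, we set
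$$\Xi_E=\sum_i\delta_{N\rho_{sc}(E)(\lambda_i-E)}.$$
Point configurations carry the vague topology. We write $\mathrm{Sine}_\beta$ for the bulk limit of the GOE or GUE with unit intensity.

### 1.3. Main Results

**Theorem 1.4.** *For every $a_0>0$ there is $C_0$ with the following property. Let $H$ be a sequence of Gaussian series of class $\beta\in\{1,2\}$, with $N\to\infty$ and*
$$\delta\ge(\log N)^{-a_0},\qquad \chi\le(\log N)^{-C_0}.$$
*Let $U\subset(-2,2)\setminus\{0\}$ be compact.*

1. *With probability tending to one, $|N^{-1}\operatorname{Tr}(H-z)^{-1}-m_{sc}(z)|\le1/\log N$ for all $z$ with $\Re z\in U$ and $(\log N)^{C_0}/N\le\Im z\le1$.*
2. *For intervals $I=I_N\subset U$ of length at least $N^{-1/3}$ and every bounded continuous $\Phi$,*
$$\frac1{|I|}\int_I\Phi(\Xi_E)\,dE\longrightarrow\mathbb E\,\Phi(\mathrm{Sine}_\beta)\quad\text{in probability.}$$
*The empirical law of the gaps $N\rho_{sc}(\lambda_i)(\lambda_{i+1}-\lambda_i)$, $\lambda_i\in I$, converges weakly in probability to the Gaudin–Mehta law.*
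3. *If $m\le N^{1/2}$, then $\Xi_E$ converges in law to $\mathrm{Sine}_\beta$ for every fixed $E\in U$.*

**Corollary 1.5.** *There is an absolute constant $C$ such that Theorem 1.4 applies to the following models as $n\to\infty$. In (1) and (2), it applies with probability tending to one over the choice of the terms.*

1. *(Random Pauli sums.) $H=m^{-1/2}\sum_ag_aP_a$, where the $P_a$ are $m\ge n^C$ independent uniform Pauli strings on $n$ qubits. Here $\beta=2$.*
2. *(Sparse SYK.) Let $\psi_1,\dots,\psi_n$ be Majorana operators, with $n,q$ even and $C\sqrt{n\log n}\le q\le n/2$. Take $H=m^{-1/2}\sum_ag_a\,i^{q/2}\prod_{j\in J_a}\psi_j$ on one parity sector, where the $J_a$ are $m\ge n^C$ independent uniform $q$-subsets. Here $\beta=2$ if $4\nmid q$ or $4\nmid n$, and $\beta=1$ if $4\mid q$ and $8\mid n$. We omit the remaining, symplectic, case.*
3. *(Central spin model.) $H=(3n)^{-1/2}\sum_{i=1}^n\sum_{k=1}^3X_{ik}\otimes\sigma_i^k$, where $\sigma_i^k$ are the Pauli matrices of qubit $i$ and the $X_{ik}$ are independent normalized GUE matrices of a common dimension at least $n^C$. Here $\beta=2$.*

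Fewer than $2n$ Pauli strings always commute with a nontrivial one, so (1) is optimal up to the exponent. The theorem does not cover $\pm1$ couplings, or SYK models with $q=O(\sqrt n)$.

The proof writes $H$ as a sum of independent copies of itself with decreasing variances, and uses each copy to improve the spectral resolution. The difficulty is that the noise has no new directions. We must show that the same $A_a$, compressed to ever smaller spectral windows, keep a gap and a small crossing norm. Violations of these properties lie in subspaces of small relative dimension, and the noise leaves such a subspace in $\log N$ steps (Lemma 4.2). As a result, the errors contract from one scale to the next.

Several ingredients come from earlier work.

- Adding Gaussian components along characteristics appears in [SW19, CEH23].
- Our two-resolvent bound is a form of eigenstate thermalization [CES21].
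- Creation and annihilation operators are used to bound norms of Gaussian series in [BKM26, BKNPW26].
- The factorization (4.2) is modeled on the one for the free Fock space [Haa97].
- The parameter $\chi$ is related in spirit to those of [Tro18, BBvH23].

### 1.4. Organization

Section 2 collects notation and tools. Section 3 reduces the multiscale estimate to two lemmas, which are proved in Section 4. Section 5 proves Theorem 1.4, and Appendix A proves Corollary 1.5.

## 2. Preliminaries

### 2.1. Notation and Conventions

Put $\ell=\lceil\log N\rceil$ and $\langle X\rangle=N^{-1}\operatorname{Tr}X$. The symbol $\Lambda$ denotes a factor $O(\ell^C)$ with an *absolute* exponent, and may change from line to line. Multiplicative constants may depend on $U$ and on all fixed parameters. An event holds *with overwhelming probability* if it fails with probability $O(e^{-c\ell^2})$.

Operators are extended to tensor products by the identity. After an orthogonal change of the $g_a$, we may assume $m\le N^2$. We may also take $\delta=\ell^{-a_0}$. For a family $(B_a)$ we write $B(u)=\sum_a u_aB_a$.

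### 2.2. Operators on Polynomials

We work with vector-valued polynomials in $g$, with the Gaussian $L^2$ norm. Multiplication by $g_a$ equals $\partial_a+\partial_a^*$, and $[\partial_a,\partial_{a'}^*]=\delta_{aa'}$. On polynomials of degree at most $k$, the gradient $\nabla$ and its adjoint have norm at most $\sqrt{k+1}$.

Given Hermitian matrices $B_a$, define $\mathrm{Col}\,x=(B_ax)_a$, $\mathrm{Row}=\mathrm{Col}^*$, and
$$b=\sum_aB_a\partial_a,\qquad\mathcal S[X]=\sum_aB_aXB_a,\qquad T[X]=(B_{a'}XB_a)_{a,a'}.$$
Then $B(g)=b+b^*$. For deterministic $X$, the commutation relation gives
$$bXb^*=\mathcal S[X]+\nabla^*T[X]\nabla,\qquad\mathrm{Row}\,Xb^*=\nabla^*T[X],\qquad bX\,\mathrm{Col}=T[X]\nabla.\tag{2.1}$$

We will fix a cutoff $d$. Norms of such operators, and inequalities between them, are understood on polynomials of degree $O(d)$. Every product that we form changes the degree by $O(d)$.

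**Lemma 2.1.** *Let $F(g)$ be a matrix polynomial of size $N^{O(1)}$ and degree $O(d/\ell^2)$. If multiplication by $F$ has norm at most $\alpha$ in the above sense, then $\|F(g)\|\le e\alpha$ with overwhelming probability.*

*Proof.* Applying $(F^*F)^{\ell^2}$ to constant basis vectors gives $\mathbb E\operatorname{Tr}(F^*F)^{\ell^2}\le N^{O(1)}\alpha^{2\ell^2}$. Now use Markov's inequality. ∎

### 2.3. Dyson Brownian Motion

We use the following result once, for a matrix of polylogarithmic size.

**Theorem 2.2** ([LSY19, Theorem 2.2 and the remark after it]). *Fix $\sigma>0$ and let $\mathfrak g\ge n^{\sigma-1}$, $\mathfrak G\le n^{-\sigma}$. Let $V$ be a deterministic real diagonal $n\times n$ matrix with $\|V\|\le1$ and*
$$c\le\Im\, n^{-1}\operatorname{Tr}(V-x-iy)^{-1}\le C\qquad(|x|\le\mathfrak G,\ \mathfrak g\le y\le10).$$
*Let $X$ be a normalized GOE or GUE matrix, $n^\sigma\mathfrak g\le t\le n^{-\sigma}\mathfrak G^2$, and $|x|\le\mathfrak G/2$. Rescale the eigenvalues of $V+\sqrt tX$ at $x$ by $n\rho_{fc}(x)$, where $\rho_{fc}$ is the density of the corresponding free convolution. Then their correlation functions converge vaguely to those of $\mathrm{Sine}_\beta$.*

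Since $\mathrm{Sine}_\beta$ is determined by its correlation functions, the point processes also converge in law.

## 3. Regularity at All Scales

### 3.1. Setting up the Induction

Fix a large absolute constant $p$, then a large $\theta$, and then a large $\nu$. Set
$$L=\ell^\theta,\quad\varepsilon=L^{-p},\quad\lambda=\varepsilon^4,\quad\gamma(\eta)=\ell^{-\nu}+(\varepsilon N\eta)^{-2},$$
$$\eta_0=\lambda\delta/L,\qquad\eta_1=\eta_0/L^2,\qquad\eta_{\min}=\varepsilon^{-7}/N.$$
Then $\gamma(\eta)\le2\varepsilon^{12}$ for $\eta\ge\eta_{\min}$. The exponents in factors $L^C$ will be absolute and independent of $p$. We choose $p$ so that every $L^C\varepsilon^{1/2}$ below is at most $L^{-2}$, and $\theta$ so that every $\Lambda$ is at most $L^{1/10}$.

For a Hermitian matrix with resolvent $G$ and a point $z=E+i\eta$, define
$$R=|G(z)|,\quad D=\eta R,\quad W_y=\Im G(E+iy),\quad\tau=\eta^{-1}\langle\cdot\rangle,$$
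$$\mathbf c_a(z)=\frac{\langle A_aW_\eta\rangle}{\langle W_\eta\rangle},\qquad\tilde A_a=A_a-\mathbf c_a(z),\qquad B_a=\eta^{1/2}R^{1/2}\tilde A_aR^{1/2}.$$
The $B_a$ are the coefficients as seen from the spectral window at $z$, and the notation of Section 2.2 refers to them. By Cauchy–Schwarz, $|\mathbf c|\le1$. Changing $\mathbf c$ by a vector $h$ changes $\mathrm{Col}$ by at most $|h|\eta^{-1/2}$ in norm.

Let $\mathsf S^\pm$ be the operators $S^\pm$ built from the $B_a$. We identify $\mathbb C^N\otimes\mathbb C^N$ with matrices, with inner product $\tau(X^*Y)$, so that $\mathsf S^-=\mathcal S$. Let $\varphi$ be $D$ viewed as a vector. Put $\mathsf P^-=\varphi\varphi^*$, and put $\mathsf P^+=\mathsf P^-$ for $\beta=1$ and $\mathsf P^+=0$ for $\beta=2$.

Let $\mathcal Y(\eta)=\{2^j\eta:j\ge0,\ 2^j\eta\le\max(1,\eta)\}$. For a matrix of bounded norm and $\eta\le3$,
$$R\asymp\sum_{y\in\mathcal Y(\eta)}W_y.\tag{3.1}$$

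**Definition 3.1** (Regularity). A matrix is *regular at $z$* if the following hold.

- **(R1)** $\mathcal E(z):=\|\mathcal S[G(z)/R]-m_{sc}(z)D\|+\|T[G(z)/R]\|+|\langle G(z)\rangle-m_{sc}(z)|\le\varepsilon$.
- **(R2)** If $\eta\le\eta_0$, then $\|\mathsf S^\pm-\alpha\mathsf P^\pm\|\le\lambda$ for some $\alpha\in\mathbb R$.
- **(R3)** $|\mathbf c(z)-\mathbf c(z+i\eta)|^2\le\gamma(\eta)\eta$, and $\mathcal G(z)^2:=\sup\langle W_\eta\tilde A(u)W_y\tilde A(u)\rangle\le\gamma(\eta)$. The supremum is over real unit vectors $u$ and $y\in\mathcal Y(\eta)$.

We also measure how far the covariance in the window is from an invariant one. Give matrices the Hilbert norm $\|X\|_z^2=\langle RX^*RX\rangle$, and use the same symbol for its tensor square. Let $\mathcal N_\beta$ be spanned by $1\otimes1$, by $\sum e_{ij}\otimes e_{ji}$ and, if $\beta=1$, by $\sum e_{ij}\otimes e_{ij}$. Define
$$\Theta(z)=(N\eta)^2\inf_{h\in\mathbb R^m,\ v\in\mathcal N_\beta}\Big\|\sum_a(A_a-h_a)\otimes(A_a-h_a)-v\Big\|_z^2.$$

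**Proposition 3.2.** *Let $C_0$ be large in terms of $a_0,\theta,\nu$. With overwhelming probability, $H$ is regular at all $z$ with $\Re z\in U$ and $\eta_{\min}\le\Im z\le3$. Moreover, $\Theta(z)\le\ell^{-\nu/10}$ at those of these points with $N\Im z\le\ell^{\nu/4}$.*

We first record some consequences of regularity. Let $\Gamma_{aa'}=\tau(B_aB_{a'})$, which is real and symmetric, and write $\gamma=\gamma(\eta)$.

**Lemma 3.3.** *Suppose that a matrix of bounded norm is regular at all heights in $[c\eta,3]$ over an energy interval containing $E$. Then the following hold at $z=E+i\eta$.*

1. *$\|\mathrm{Col}\|\le\Lambda$, $\operatorname{Tr}\Gamma\le\Lambda$ and $\|\Gamma\|\le\Lambda\gamma$.*
2. *For $\omega$ in this region with $|\Re\omega-E|\lesssim\Im\omega$, we have $|\mathbf c(\omega)-\mathbf c(z)|^2\le\Lambda\gamma\Im\omega$ and*
$$\|\mathcal S[G(\omega)/R]-m_{sc}(\omega)D\|+\|T[G(\omega)/R]\|\lesssim\varepsilon.$$
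3. *$\|B(u)\|^2\le\Lambda\varepsilon$ for unit $u\in\mathbb C^m$. If $\eta\le\eta_0$, then $\|\mathsf S^\pm-\mathsf P^\pm\|\le\Lambda\varepsilon$.*

*Proof.* Summing (R3) gives $|\mathbf c(z)-\mathbf c(E+iy)|^2\lesssim\gamma y$ for $y\in\mathcal Y(\eta)$. The bound on $\|\Gamma\|$ then follows from (R3) and (3.1).

Write $D_\omega$ for the weight $D$ at $\omega$. By (R1) at $E+iy$,
$$\Big\|D_{E+iy}^{1/2}\sum_a\tilde A_aW_y\tilde A_aD_{E+iy}^{1/2}\Big\|\lesssim1.$$
Since $D\le D_{E+iy}$, summing over $y$ bounds $\|\mathrm{Col}\|$. For $y'\le y$, the same estimate gives $\sum_a\langle W_{y'}\tilde A_aW_y\tilde A_a\rangle\lesssim\langle|G(E+iy')|\rangle\lesssim\ell$. This bounds $\operatorname{Tr}\Gamma$.

For the first claim in (2), move vertically to reduce to $\Im\omega\asymp\eta$. Then Cauchy–Schwarz gives $|\langle\tilde A(u)\Im G(\omega)\rangle|^2\lesssim\|\Gamma\|\eta$. The second claim follows from (R1) at $\omega$, because $D\lesssim D_\omega$ and the change of centering costs $\Lambda\gamma^{1/2}$.

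For real unit $u$, the matrix $B(u)XB(u)$ is a compression of $T[X]$. Thus (2) and (3.1) bound $\|B(u)\|^2$, and complex $u$ are handled by splitting into real and imaginary parts. Finally, $D=W_\eta/R$, so $\tau(D\mathcal S[D])$ can be evaluated both by (R1) and by (R2). Comparing the results gives $\alpha=1+O(\Lambda\varepsilon)$. ∎

### 3.2. Proof of Proposition 3.2

The following two lemmas are proved in Section 4.

**Lemma 3.4** (Initial Scale). *If $C_0$ is large enough, then with overwhelming probability $\|H\|\lesssim1$, and $H$ is regular over $U$ at all heights in $[\eta_1,3]$ with half the stated tolerances.*

**Lemma 3.5** (Inductive Step). *Let $\eta\in[\eta_{\min},\eta_1]$, $t\in[L\eta,2L\eta]$ and $z=E+i\eta$. Let $H_0$ be deterministic, of bounded norm, and real if $\beta=1$. Suppose that $H_0/\sqrt{1-t}$ is regular at heights in $[2\eta,3]$ and energies within $\ell^{-2}$ of $E$. Let $\mathbf c^0$ be the centering vector of $H_0$ at $z+tm_{sc}(z)$, and put*
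$$H'=H_0+\sqrt t\sum_ag_a(A_a-\mathbf c^0_a).$$
*With overwhelming probability, $H'$ satisfies the following.*

1. *$\mathcal E(z)\le\mathcal E(z+i\eta)+\Lambda\varepsilon/L$.*
2. *(R2) holds at $z$ with tolerance $\Lambda\lambda/\sqrt L$.*
3. *$\mathcal G(z)\le\mathcal G(z+i\eta)+(\Lambda\gamma/L)^{1/2}$ and $|\mathbf c(z)-\mathbf c(z+i\eta)|^2\le\Lambda\gamma\eta/L$.*
4. *$\Theta(z)\le\Lambda\Theta_0/L$, where $\Theta_0$ is any deterministic number exceeding the value of $\Theta$ for $H_0$ at $z+tm_{sc}(z)$.*

*Proof of Proposition 3.2.* We start on a neighborhood of $U$ and halve the height $O(\ell)$ times. Each step shrinks the energy range by $O(\ell^{-2})$.

For one dyadic range of heights, fix $t$ and write $H=H_0+\sqrt tA(g)$, where $H_0/\sqrt{1-t}$ is an independent copy of $A(g)$. Condition on $H_0$, which satisfies the induction hypothesis. Apply Lemma 3.5 on a grid of mesh $N^{-C}$. All quantities are Lipschitz with constants $N^{O(1)}$, so the conclusions extend from the grid to all $z$ in the range.

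A statement about $H'$ at $z$ is a statement about $H$ at $z+s(z)$, where $s(z)=\sqrt t\,\mathbf c^0\cdot g$. (The proof of (1) bounds increments only, so it applies equally with the shifted reference value of $m_{sc}$.) The shift is continuous in $E$ and at most $\ell\sqrt t$ in size. By the intermediate value theorem, the shifted points cover the new energy range.

Each step adds at most a fraction $\ell^{-2}$ of their tolerances to $\mathcal E$ and $\mathcal G$, and proves the other conditions outright. The failure probability at most doubles at each step, apart from an added $O(e^{-c\ell^2})$. Together with Lemma 3.4, this proves regularity.

If $N\eta\le\ell^{\nu/2}$, then Lemma 3.3 gives $\Theta\le(N\eta)^2\operatorname{Tr}\Gamma^2\le\Lambda\varepsilon^{-2}$. The norms $\|\cdot\|_z$ at nearby points of comparable height are comparable. Thus part (4) gains a factor $L^{-1/2}$ each time the height is divided by $L$. For $N\eta\le\ell^{\nu/4}$ we obtain
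$$\Theta\le\Lambda\varepsilon^{-2}L^{1/2}\ell^{-\nu/8}\le\ell^{-\nu/10}.\qquad∎$$

## 4. The Inductive Step and the Initial Scale

Until Section 4.5 we work in the setting of Lemma 3.5. For $\zeta=E\pm iy$ with $y\in[\eta,2]$, put $\sigma=m_{sc}(\zeta)$ and $\omega=\zeta+t\sigma$. Then $|\Im\omega|\asymp t+y$.

Let $G_0$ be the resolvent of $H_0$. The symbols $R,D,B_a,\tau,\varphi$ now refer to $H_0$ at $\omega(z)$, with the scalar factor $\Im\omega(z)$ in their definitions replaced by $t$. This replacement and the scaling by $\sqrt{1-t}$ change the bounds of Definition 3.1 and Lemma 3.3 only by constant factors, since $t\ll\varepsilon$.

Set $M=M(\zeta)=G_0(\omega)/R$. Then $\|M\|\lesssim1$, and $M$ is $O(1/t)$-Lipschitz in $\zeta$ in each half-plane. We study
$$\mathsf G(\zeta):=R^{-1/2}(H'-\zeta)^{-1}R^{-1/2}=(M^{-1}+b+b^*+\sigma D)^{-1}.$$
By (2.1) and Lemma 3.3,
$$\Delta:=bMb^*-\sigma D=\Delta_0+\nabla^*T[M]\nabla,\qquad\|\Delta_0\|+\|T[M]\|\lesssim\varepsilon,\tag{4.1}$$
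with $\Delta_0$ deterministic. We take $j_*=\lceil L\ell^2\rceil$, $d=j_*\ell^2$ and $Q=Mb^*$. Estimates for $bM$ follow from those for $Q$ by taking adjoints and replacing $\zeta$ by $\bar\zeta$.

### 4.1. Factorization of the Resolvent

Define formal power series
$$G[x]=\sum_jx^jG^{(j)}=(M^{-1}+x(b+b^*)+x^2\sigma D)^{-1},\qquad\hat G[x]=(1+xMb^*)^{-1}M(1+xbM)^{-1}.$$
Each $G^{(j)}$ is a matrix polynomial in $g$ of degree at most $j$. Comparing inverses gives
$$G[x]=\hat G[x]+x^2\hat G[x]\,\Delta\,G[x].\tag{4.2}$$
Let $\mathcal C=\sum_{j\le j_*}(-Mb^*)^j$ and $\mathcal A=\sum_{j\le j_*}(-bM)^j$.

**Lemma 4.1.** *For $j=O(j_*)$ we have $\|Q^j\|\le\Lambda e^{-cjy/(t+y)}$. Moreover,*
$$\sum_{j\le j_*}G^{(j)}=\mathcal CM\mathcal A+O(L^C\varepsilon).$$
*With overwhelming probability, this polynomial equals $\mathsf G$ up to $O(e^{-c\ell^2})$, and $\|\mathsf G\|\le\Lambda(1+t/y)^2$.*

*Proof.* We have $M^*DM=(t/\Im\omega)\Im G_0(\omega)/R$. Hence (2.1), (3.1) and Lemma 3.3 give
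$$Q^*DQ\le rD+Cd\varepsilon,\qquad Q^*Q\lesssim bb^*\le\Lambda(D+d\varepsilon),\qquad r=\frac{t\Im\sigma}{\Im\omega}=1-\frac{\Im\zeta}{\Im\omega}.$$
Put $V=D+\sqrt{d\varepsilon}$. Then $Q^*Q\le\Lambda V$ and $Q^*VQ\le(r+\Lambda\sqrt{d\varepsilon})V$. Iterating proves the first claim.

Next, solve (4.2) by a Neumann series in the norm $\sum_{j\le j_*}e^{c'j/L}\|G^{(j)}\|$, with $c'$ small. In this norm $\hat G$ has size at most $\Lambda L^2$, and $\|\Delta\|\lesssim d\varepsilon$. This proves the displayed formula, and shows that $G^{(j_*)}$ and $G^{(j_*-1)}$ are $O(e^{-c\ell^2})$. Finally,
$$\mathsf G^{-1}\sum_{j\le j_*}G^{(j)}=1+(B(g)+\sigma D)G^{(j_*)}+\sigma DG^{(j_*-1)}.$$
Lemma 2.1 completes the proof. ∎

From now on we identify $\mathsf G$ with this polynomial.

### 4.2. Escape from Small Subspaces

For an operator $V$ on $\mathbb C^N\otimes\mathcal H$, with $\mathcal H$ finite dimensional, put
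$$[\![V]\!]=\|(\tau\otimes\mathrm{id})(V^*V)\|^{1/2}\le\|V\|_2:=\big((\tau\otimes\operatorname{Tr})(V^*V)\big)^{1/2}.$$
The inequality $V^*V\le N\cdot1\otimes\operatorname{Tr}_1(V^*V)$ shows that $\|V\|\le N[\![V]\!]$.

**Lemma 4.2.** *Let $V\ge0$ be deterministic and $j\le j_*$. There is a deterministic $V_j\ge0$ with $\|V_j\|_2\le\|V\|_2$ such that*
$$Q^{*j}VQ^j\le\Lambda d\,[\![V]\!]+V_j.$$
*For $j\ge\ell$, the term $V_j$ may be omitted.*

*Proof.* The bound on $\nabla^*$ gives $Q^*VQ\le Cd\,(\mathcal S\otimes\mathrm{id})[M^*VM]$. Write $\mathcal S=D\,\tau(D\,\cdot)+\mathcal S^\circ$. By Lemma 3.3, $\mathcal S^\circ$ has norm at most $\Lambda\varepsilon$ on the Hilbert space of matrices.

Define $V_0=V$ and $V_{k+1}=Cd\,|(\mathcal S^\circ\otimes\mathrm{id})[M^*V_kM]|$. By Cauchy–Schwarz,
$$Q^*V_kQ\le C'd\,[\![V_k]\!]+V_{k+1}.$$
The map $\mathcal S^\circ\otimes\mathrm{id}$ has norm at most $\Lambda\varepsilon$ for both $\|\cdot\|_2$ and $[\![\cdot]\!]$. For the latter, apply it to $V(1\otimes\xi)$ for each $\xi\in\mathcal H$. Since $\Lambda d\varepsilon\ll1$, both norms of $V_k$ decrease by a factor $e$ at each step.

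Iterating the last display, with $\|Q^k\|\le\Lambda$, proves the inequality. For $j\ge\ell$ we have $\|V_j\|\le Ne^{-\ell}[\![V]\!]\le[\![V]\!]$. ∎

**Lemma 4.3.** *For every deterministic matrix $X$ and $3\ell\le j\le j_*$,*
$$\|T[X]Q^j\|+\|T[X]\nabla Q^j\|\le L^C\varepsilon^2\|X\|.$$

*Proof.* Let $\|X\|=1$ and $V=T[X]^*T[X]$. The blocks of $V$ are $\mathcal S[X^*B_aB_{a'}X]$. By (R2),
$$\|V\|_2^2\lesssim\lambda^2\sum_{a,a'}\|B_aB_{a'}\|_2^2+\sum_{a,a'}|\tau(XDX^*B_aB_{a'})|^2\lesssim(\lambda^2\|\mathrm{Col}\|^2+\|\Gamma\|)\operatorname{Tr}\Gamma\le\Lambda\lambda^2.$$
Lemma 4.2 now gives $\|T[X]Q^k\|\le L^C\lambda^{1/2}=L^C\varepsilon^2$ for all $k\ge\ell$.

For the second term, use
$$\nabla Q^j=Q^j\nabla+\sum_{k<j}Q^kM\,\mathrm{Col}\,Q^{j-k-1}.$$
Only the terms with $k<\ell$ remain to be bounded. For these, Lemma 4.2 gives $Q^{*k}VQ^k\le\Lambda d\lambda+V_k$. The deterministic matrix $V'=\mathrm{Row}\,M^*V_kM\,\mathrm{Col}$ has $\|V'\|_2\le\Lambda\lambda$. Since $j-k-1\ge\ell$, a second application of Lemma 4.2, to $V'$, finishes the proof. ∎

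### 4.3. One Resolvent

**Lemma 4.4.** *Let $X=\mathsf G(z)-\mathsf G(z+i\eta)$. With overwhelming probability,*
$$\|\mathcal S[X]\|+\|T[X]\|+|\tau(DX)|\le\Lambda\varepsilon/L.$$

*Proof.* Both $\mathcal S[X]$ and $T[X]$ have the form $\mathrm{Row}\,(X\otimes\mathsf F)\,\mathrm{Col}$. Here $\mathsf F$ is either the identity or the flip of two copies of $\mathbb C^m$. It commutes with everything between $\mathrm{Row}$ and $\mathrm{Col}$, so we suppress it.

The quantity $\tau(DX)$ has the same form, with $\mathrm{Col}$ replaced by the vector $D^{1/2}$. In that case $\|bY\mathrm{Col}\|\le(\Lambda d\gamma)^{1/2}\|Y\|$ for every deterministic $Y$. This is stronger than each bound on such a factor used below.

Let $F_j(\zeta)=\mathrm{Row}\,G^{(j)}\mathrm{Col}$. From $F_0$ we subtract $\sigma D$, $0$ or $\sigma$ in the three respective cases. The subtracted terms change by only $O(\eta)\ll\varepsilon/L$ between $z$ and $z+i\eta$.

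*Case 1: $j\le30\ell$.* Here we may use the cutoff $\ell^4$ in place of $d$. Continue $\sigma$ analytically to the disc $|\zeta-z|\le t/\ell$. On this disc $\Im\omega\asymp t$ and $r\le1+C/\ell$, so the proof of Lemma 4.1 still gives $\|Q^j\|\le\Lambda$.

By (2.1) and (4.1), each of $\Delta$, $\mathrm{Row}\,Mb^*$ and $bM\,\mathrm{Col}$ is $O(\Lambda\varepsilon)$. Thus (4.2) gives $\|F_j\|\le\Lambda\varepsilon$ on the disc. Cauchy's estimate yields
$$\|F_j(z)-F_j(z+i\eta)\|\le\Lambda\varepsilon/L.$$

*Case 2: $30\ell<j\le j_*$.* We show that $\|F_j\|\le L^C\varepsilon^2$, and call terms of this size negligible. Expand (4.2) in powers of $\Delta$. Terms with two or more factors $\Delta$ are negligible. A term with no $\Delta$ has a power of $Mb^*$ next to $\mathrm{Row}$, or of $bM$ next to $\mathrm{Col}$, of length at least $j/2$. It is negligible by (2.1) and Lemma 4.3.

In a term with one $\Delta$, a factor $\mathrm{Row}\,Mb^*$ or $bM\,\mathrm{Col}$ supplies a second $\varepsilon$. This leaves only
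$$\mathrm{Row}\,M(bM)^i\,\Delta\,(Mb^*)^kM\,\mathrm{Col},\qquad i+k=j-2.$$
By symmetry we may assume $i\ge k$. The contribution of $\nabla^*T[M]\nabla$ is negligible by the adjoint of Lemma 4.3. For $\Delta_0$, apply the identity
$$(bM)Y(Mb^*)=\Psi(Y)+\nabla^*T[MYM]\nabla,\qquad\Psi(Y):=\mathcal S[MYM],$$
a total of $s=\min(k,\ell)$ times.

The iterates of $\Psi$ are bounded by $\Lambda$ in operator norm. Indeed, Cauchy–Schwarz reduces this to bounding the iterates of $V\mapsto\mathcal S[M^*VM]$ at $V=1$, for $\zeta$ and $\bar\zeta$, which is done as in Lemma 4.1. Hence all the crossing terms produced are negligible by Lemma 4.3.

If $s=k$, the remaining term ends in $(bM)^{i-s-1}T[M\Psi^s(\Delta_0)M]\nabla$, which is also negligible.

If $s=\ell$, note that $\tau(D^2M^2)=t\langle G_0(\omega)^2\rangle=O(\varepsilon)$, by (R1) and Cauchy's estimate. Since $\mathcal S=\mathsf P^-+O(\Lambda\varepsilon)$, the map $\Psi^2$ has norm at most $\Lambda\varepsilon$ for $\|\cdot\|_2$. Thus $\|\Psi^\ell(\Delta_0)\|\lesssim\sqrt N(\Lambda\varepsilon)^{(\ell-1)/2}$, which is negligible.

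We conclude by applying Lemma 2.1 in each case and summing over $j$. ∎

### 4.4. Several Resolvents

Consider $k\le4$ tensor factors. Factor $i$ carries either $B_a,M(\zeta_i),\mathsf G(\zeta_i)$ or their transposes, and we mark its operators with the index $i$. All previous lemmas hold for the transposes by complex conjugation.

Let $\mathsf S_{ij}=\sum_aB_a^{(i)}B_a^{(j)}$, and let $\mathsf P_{ij}$ be the corresponding $\mathsf P^\pm$. Put $\kappa_{ij}=1-t\langle G_0(\omega_i)G_0(\omega_j)\rangle$. If $\zeta_i,\zeta_j$ lie in the same half-plane, then $\kappa_{ij}=1+O(\varepsilon)$ by (R1) and Cauchy's estimate. Otherwise, the resolvent identity gives
$$\kappa_{ij}=\frac{\zeta_i-\zeta_j}{\omega_i-\omega_j}+O(\varepsilon),\qquad|\kappa_{ij}|\asymp\min\Big(1,\frac{y_i+y_j}t\Big).\tag{4.3}$$

**Lemma 4.5.** *We have $\mathsf G_1\cdots\mathsf G_k=\mathcal C_1\cdots\mathcal C_k\,\mathcal X\,\mathcal A_1\cdots\mathcal A_k+O(L^C\varepsilon)$, where*
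$$\mathcal X=M_1\cdots M_k\sum_\pi\prod_{\{i,j\}\in\pi}\kappa_{ij}^{-1}\mathsf P_{ij}M_iM_j$$
*and $\pi$ runs over the partial matchings of $\{1,\dots,k\}$.*

*Proof.* For $i\ne j$, we have exactly
$$[1+b_iM_i,\,1+M_jb_j^*]=M_j\mathsf S_{ij}M_i=:Z_{ij}.$$
Also $b_iM_i\mathsf S_{ij}=\mathrm{Row}_j\,T[M_i]\nabla=O(L^C\varepsilon)$, and likewise for $\mathsf S_{ij}M_jb_j^*$. Therefore
$$(1+M_jb_j^*)(1+b_iM_i)=(1+b_iM_i)(1-Z_{ij})(1+M_jb_j^*)+O(L^C\varepsilon).$$
Inverting, we obtain
$$\mathcal A_i\mathcal C_j=\mathcal C_j(1-Z_{ij})^{-1}\mathcal A_i+O(L^C\varepsilon).\tag{4.4}$$
Here $(1-Z_{ij})^{-1}=1+\kappa_{ij}^{-1}M_j\mathsf P_{ij}M_i+O(L^C\varepsilon)$, by Lemma 3.3 and (4.3).

The $\mathcal C_i$ commute with one another, as do the $\mathcal A_i$. A deterministic operator commutes with both on the factors where it acts trivially. Thus (4.4) moves all the $\mathcal C_i$ to the left and all the $\mathcal A_i$ to the right.

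Expand the deterministic middle factor. The matchings give $\mathcal X$. Every other term contains two $\mathsf P$'s sharing one index, separated only by bounded operators on single factors or on disjoint pairs. The Schmidt coefficients of $\varphi$ are $O((Nt)^{-1/2})$, so such a term is $O(L^C/(Nt))$. ∎

For two factors, write $\mathsf K(\zeta_1,\zeta_2)=\mathsf G(\zeta_1)\otimes\mathsf G(\zeta_2)^{\mathsf T}$, with heights in $\mathcal Y(\eta)$.

**Lemma 4.6.** *Let $Y$ be a deterministic contraction into $\mathbb C^N\otimes\mathbb C^N$, with $[\![YY^*]\!]\le\varepsilon$ with respect to each factor. Put*
$$h(z)=\frac{\varphi^*\mathsf K(z,\bar z)Y}{\varphi^*\mathsf K(z,\bar z)\varphi},\qquad\hat Y=Y-\varphi h(z).$$
*With overwhelming probability,*
$$\|h(z)\|\le\Lambda,\quad\|h(z)-h(z+i\eta)\|\le\Lambda/L,\quad\|\hat Y^*\mathsf K\hat Y\|\le\Lambda,\quad|\varphi^*\mathsf K\varphi|\le\Lambda L.$$
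*Moreover, $\hat Y^*\mathsf K\hat Y$ changes by at most $\Lambda/L$ when a height changes from $\eta$ to $2\eta$. If $\beta=2$, then also $\|Y^*(\mathsf G(\zeta_1)\otimes\mathsf G(\zeta_2))Y\|\le\Lambda$.*

*Proof.* Let $Y_+=(Y,\varphi)$ and $\kappa=\kappa_{12}$. Note that $[\![\varphi\varphi^*]\!]\lesssim1/(Nt)$. Define polynomials $F,f,f'$ by
$$f=\kappa Y_+^*\mathsf K\varphi,\qquad f'=\kappa\varphi^*\mathsf KY_+,\qquad Y_+^*\mathsf KY_+=F+\kappa^{-1}ff'.$$

The previous proof and Lemma 3.3 give $b_iM_i\varphi=O(L^C\varepsilon)$. We also have $\mathcal X\varphi=\kappa^{-1}M_1M_2\varphi$. Up to $O(L^C\varepsilon)$, Lemma 4.5 therefore identifies $F,f,f'$ with
$$Y_+^*\mathcal C_1\mathcal C_2M_1M_2\mathcal A_1\mathcal A_2Y_+,\qquad Y_+^*\mathcal C_1\mathcal C_2M_1M_2\varphi,\qquad\varphi^*M_1M_2\mathcal A_1\mathcal A_2Y_+.$$
By Lemma 4.2, we may truncate each $\mathcal C_i$ and $\mathcal A_i$ here at degree $\ell$, with error $L^C\varepsilon^{1/2}\le L^{-2}$. The truncated sums are bounded by $\Lambda$. By telescoping, they are $(\Lambda/t)$-Lipschitz in $\zeta_i$. Lemma 2.1 transfers both properties to $F,f,f'$, up to $O(L^{-2})$.

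The $\varphi$-component of $f'$ is $1-\kappa+O(L^{-2})$. This gives the claims about $h$ and $\varphi^*\mathsf K\varphi$.

Now restrict $F,f,f'$ to $\hat Y$. Resolvents of $H'$ commute, so $\varphi^*\mathsf K$ is symmetric in $\zeta_1,\zeta_2$. By the choice of $h$, both $f$ and $f'$ then vanish at $(z,\bar z)$ and at $(\bar z,z)$. By (4.3) and the Lipschitz bound, they are $O(\Lambda|\kappa|)$ everywhere.

Hence $\kappa^{-1}ff'=O(\Lambda)$. When a height changes from $\eta$ to $2\eta$, each of $F,f,f',\kappa$ changes by at most $\Lambda/L$. The same is then true of $\kappa^{-1}ff'$.

In the last claim $\mathsf P_{12}=0$, so the truncation argument applies directly. ∎

*Proof of Lemma 3.5.* Primes denote quantities for $H'$, whose norm is bounded by Lemma 3.4. By (3.1),
$$\mathsf R:=\sum_{y\in\mathcal Y(\eta)}\Im\mathsf G(E+iy)\asymp R^{-1/2}R'R^{-1/2}.$$

*Part (3).* Apply Lemma 4.6 to $Yu=B(u)/(\Lambda\gamma)^{1/2}$. This is allowed because
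$$[\![YY^*]\!]^2\le\|(\tau\otimes\mathrm{id})YY^*\|\le\frac{\|\mathrm{Col}\|^2}{\gamma(Nt)^2}\le\varepsilon^2.$$
Subtracting $\varphi h(z)$ changes the centering to $\mathbf c^0+(\Lambda\gamma t)^{1/2}h(z)$. By the definition of $h$, this is exactly $\mathbf c'(z)$. Consequently,
$$|\mathbf c'(z)-\mathbf c^0|^2\le\Lambda\gamma t,\qquad|\mathbf c'(z)-\mathbf c'(z+i\eta)|^2\le\Lambda\gamma\eta/L.\tag{4.5}$$
The forms in (R3) are $\Lambda\gamma$ times linear combinations of four forms $\hat Y^*\mathsf K\hat Y$. They change by at most $\Lambda\gamma/L$ when the heights equal to $\eta$ are doubled. By (4.5), recentering at $z+i\eta$ changes their square roots by at most $(\Lambda\gamma/L)^{1/2}$. This proves (3).

By (4.5) and Lemma 4.1, we may use the centering $\mathbf c^0$ in parts (1) and (2). The cost is $L^C\gamma^{1/2}\ll\lambda/L$.

*Part (1).* Lemma 4.1, at heights $y\ge t$, gives
$$D'\le t|H'-E-it|^{-1}\lesssim t\sum_{y\in\mathcal Y(t)}W_y'\le\Lambda D.$$
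So Lemma 4.4 bounds the increments in (R1), with the weight $D'$, by $\Lambda\varepsilon/L$. The reference value $m_{sc}$ changes by $O(\eta)$, and $D'_z\le D'_{z+i\eta}$. This proves (1).

*Part (2).* Let $\mathsf S^\circ=\mathsf S^--\alpha\mathsf P^-$, with $\alpha$ from (R2) for $H_0$. We have
$$[\![\mathsf S^\pm]\!]^2=\Big\|\sum_{a,a'}\Gamma_{aa'}B_aB_{a'}\Big\|\le\Lambda\gamma.$$
Thus Lemma 4.6 applies to $Y=|\mathsf S^\circ/(C\lambda)|^{1/2}$. Write $\mathsf S^\circ=C\lambda YJY^*$ with $J$ a Hermitian contraction, and put $\mathbf R=(\mathsf R\otimes\mathsf R^{\mathsf T})^{1/2}$.

The lemma gives $\|\mathbf R\hat Y\|\le\Lambda$ and $\|\mathbf R\varphi\|\le\Lambda\sqrt L$. Substitute $Y=\hat Y+\varphi h$ and set $\alpha'=\alpha+C\lambda\,hJh^*$. Then
$$\frac\eta t\,\|\mathbf R(\mathsf S^--\alpha'\mathsf P^-)\mathbf R\|\le\Lambda\lambda/\sqrt L.$$
Up to a constant factor, the left side bounds the quantity in (R2) for $H'$. For $\beta=2$, the last claim of Lemma 4.6 handles $\mathsf S^+$ in the same way.

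*Part (4).* Choose a tensor nearly attaining the infimum that defines $\Theta$ for $H_0$. Apply $X\mapsto t^{1/2}R^{1/2}XR^{1/2}$ to both of its factors, and call the result $v\in(\mathbb C^N)^{\otimes4}$.

The image of $\mathcal N_\beta$ under this map is spanned by the vectors $\varphi_{ij}\otimes\varphi_{kl}$, over the perfect matchings with $\mathsf P_{ij}\mathsf P_{kl}\ne0$. We may thus take $v$ orthogonal to these vectors. Since $(\eta/t)^2\le L^{-2}$, it suffices to show
$$|\langle v,\mathsf G_1\mathsf G_2\mathsf G_3\mathsf G_4v\rangle|\lesssim L\|v\|^2.$$

By Lemma 3.3(3), $b_iM_i$ has norm at most $(\Lambda d\varepsilon)^{1/2}$ on scalar polynomials times $v$. By Lemmas 4.5 and 2.1, we therefore only need to bound $\langle v,\mathcal Xv\rangle$.

Matchings with at most one pair contribute $O(L)\|v\|^2$. Since $M(z)$ is unitary and commutes with $D$, (4.3) gives $M_iM_j\varphi_{ij}=\varphi_{ij}+O(|\kappa_{ij}|)$, and similarly for the adjoint. By orthogonality, a perfect matching contributes at most
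$$C\,\frac{(|\kappa_{ij}|+|\kappa_{kl}|)^2}{|\kappa_{ij}\kappa_{kl}|}\,\|v\|^2\lesssim L\|v\|^2.\qquad∎$$

### 4.5. Proof of Lemma 3.4

For real unit $u$, the matrix $A(u)^2$ is a compression of $(A_{a'}A_a)_{a,a'}$. Hence $\|A(u)\|^2\le\chi$ and $|\mathbf c(z)|^2\le\chi$. For large $C_0$, this proves (R3) and makes the centering negligible.

Now take $H_0=0$, $t=1$, $R=D=1$, $B_a=A_a$ and $M=\sigma=m_{sc}(\zeta)$, allowing heights up to $3$. Then $\mathsf G=(H-\zeta)^{-1}$ and $bb^*=1+O(d\chi)$. In particular, $\|H\|\lesssim1$ by Lemma 2.1.

The proofs of Lemma 4.1 and of (4.4) apply with $1/\eta_1$ in place of $L$ and $\chi$ in place of $\varepsilon$. The inverse in (4.4) is $O(1/\eta_1)$, since $|\sigma|\le1-c\eta_1$. All errors below are $O(\eta_1^{-C}\chi^{1/2})$, which is as small a power of $\ell$ as we wish.

By (2.1), $\mathrm{Row}\,\mathcal C$ and $\mathcal A\,\mathrm{Col}$ equal $\mathrm{Row}$ and $\mathrm{Col}$ up to such errors. Likewise, $\mathcal A$ acts as the identity on scalar polynomials times a fixed vector. This proves (R1).

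For (R2), let $S=S^\pm$ and $Y=|S-P^\pm|^{1/2}$. Since $b_iS$ is negligible and $SP^\pm=P^\pm$, the operator $b_iY$ is negligible too. Up to these errors, (4.4) gives
$$Y\mathsf G_1\mathsf G_2Y=\sigma_1\sigma_2\,Y(1-\sigma_1\sigma_2S)^{-1}Y.$$
On the range of $Y$, the spectrum of $S$ lies in $[-1,1-\delta]$. Also $\sigma_1\sigma_2$ stays away from $-1$, because $0\notin U$. Thus the right side is $O(1/\delta)$.

By (3.1), the norm in (R2), with $\alpha=1$, is $O(\eta\ell^2/\delta)\ll\lambda$ for $\eta\le\eta_0$. A grid argument makes these bounds uniform. ∎

## 5. Proof of Theorem 1.4

Part (1) is contained in Proposition 3.2. For the other parts we apply that proposition twice. The first application has tolerance $\varepsilon$, and we put $K_0=\varepsilon^{-7}$. The second has a larger $\theta$, chosen so that its tolerance $\varepsilon'$ is at most $K_0^{-100}$, and we put $K=(\varepsilon')^{-7}$. In both we take $\nu$ so large that $\ell^{-\nu/20}\le K^{-20}$. These choices determine $C_0$. Set
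$$t=K_0^2/N,\qquad w=K_0^3/N,\qquad\eta_2=K_0^{10}/N,\qquad\eta_*=K/N.$$

Write $H=H_0+\sqrt tA(g)$ as before, and condition on an $H_0$ satisfying both sets of conclusions. Fix $E$. The symbols $R,W,\mathbf c,\tilde A$ now refer to $H_0$ at $z=E+i\eta_*$. Put $V=\tilde A(g)$ and $H'=H_0+\sqrt tV$. Let $\Pi_0$ and $\Pi$ be the spectral projections of $H_0$ onto the intervals around $E$ of radii $\eta_2$ and $\eta_*$.

For the first application, $\gamma(y)y\le1/(K_0N)$ on $[\eta_2,\eta_*]$. So (R3) and Lemma 3.3 give
$$|\mathbf c(z)-\mathbf c(E+i\eta_2)|^2+|\mathbf c(z)-\mathbf c(z+w)|^2\le1/N.\tag{5.1}$$

**Proposition 5.1.** *Uniformly in such $H_0$, in $E$ and in $|x-E|\le w$, the eigenvalues of $H'$, centered at $x$ and rescaled by $N\rho_{sc}(E)$, converge in law to $\mathrm{Sine}_\beta$.*

*Proof. Step 1: the covariance in the window.* Let $X$ be a normalized $N\times N$ GOE or GUE matrix and $\xi=\langle XW\rangle/\langle W\rangle$. Then $\mathbb E\xi^2\lesssim\eta_*/K^2$.

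The map $Y\mapsto Y-\langle YW\rangle/\langle W\rangle$ is bounded for $\|\cdot\|_z$ and annihilates the identity. Apply it to both factors in the bound on $\Theta(z)$, and symmetrize each factor if $\beta=1$. We obtain, for some real $\alpha$,
$$\mathbb E\,V\otimes V=\alpha\,\mathbb E\,(X-\xi)\otimes(X-\xi)+\mathfrak r,\qquad\|\mathfrak r\|_z\lesssim K^{-20}.\tag{5.2}$$

Let $f$ be a function of $H_0$ with $|f|\lesssim W$, and let $u_i,u_j$ be eigenvectors of $H_0$ in the range of $\Pi$. Then
$$\mathbb E\langle u_i,VfVu_j\rangle=\alpha\langle f\rangle\delta_{ij}+O\big((1+|\alpha|)/K\big).\tag{5.3}$$
Indeed, the first term of (5.2) is explicit, and $\mathfrak r$ contributes $O(K^{3/2}\|\mathfrak r\|_z)$ by Cauchy–Schwarz. Taking $f=W$ and comparing with (R1) gives $\alpha=1+o(1)$.

The local law shows that $n:=\operatorname{rank}\Pi\asymp K$. By (5.2), the covariances of $\Pi V\Pi$ and $\sqrt\alpha\,\Pi(X-\xi)\Pi$ differ by $O(K^{-18}/N)$ in norm. Couple these Gaussian matrices through the square roots of their covariances. Since $\sqrt t\,\xi=o(1/N)$, we get
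$$\Pi H'\Pi=\Pi H_0\Pi+\sqrt{\alpha t}\,\Pi X\Pi+o(1/N)\quad\text{in probability.}\tag{5.4}$$

*Step 2: removing the other eigenvalues.* Let $R_2=|G_0(E+i\eta_2)|$. By (5.1), Lemma 3.3(1), and Lemma 2.1 with cutoff $\ell^2$,
$$\sqrt t\,\|R_2^{1/2}VR_2^{1/2}\|\le\Lambda(t/\eta_2)^{1/2}=\Lambda K_0^{-4}.$$
So for $|x-E|\le3w$, the compression of $H'-x$ to $1-\Pi_0$ is invertible by a Neumann series. Its Schur complement is
$$\Pi_0H'\Pi_0-x-t\,\Pi_0V\frac{1-\Pi_0}{H_0-E}V\Pi_0+O(\Lambda tK_0^{-4}),$$
and the error is $o(1/N)$. The same formula holds for $\Pi H'\Pi$, with $\Pi-\Pi_0$ in place of $1-\Pi_0$. The two expressions differ by $t\,\Pi_0VFV\Pi_0$, where $F=(1-\Pi)/(H_0-E)$.

We have $F=G_0(z)+f$ with $|f|\lesssim W$. By (R1) and (5.3), there is a real $\sigma=O(1)$ with
$$\mathbb E\langle u_i,VFVu_j\rangle=\sigma\delta_{ij}+O(\varepsilon').$$
This entry is a quadratic form in $g$ with matrix $U_i^*(F/R)U_j$, where $U_ju=R^{1/2}\tilde A(u)u_j$. By Lemma 3.3, $\|U_j\|^2\le\Lambda\varepsilon'$ and $\|U_j\|_{HS}^2\le\Lambda$. Its variance is therefore at most $\Lambda\varepsilon'$.

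Since $\operatorname{rank}\Pi_0\lesssim K_0^{10}$, it follows that $t\,\Pi_0VFV\Pi_0=t\sigma\Pi_0+o(1/N)$ in probability. By Sylvester's law of inertia, the eigenvalues of $H'$ within $2w$ of $E$ match those of $\Pi H'\Pi-t\sigma$ up to $o(1/N)$.

*Step 3: relaxation.* Subtract $E$ from the right side of (5.4) and divide by $\eta_*$. The result has the form in Theorem 2.2, with dimension $n$ and time $\hat t\asymp K_0^2/K$. Take $\mathfrak g=2K_0/K$ and $\mathfrak G=n^{-1/4}$.

For $|x|\le\mathfrak G$ and $\mathfrak g\le y\le1$, the local law shows that the Stieltjes transform of the initial matrix at $x+iy$ has imaginary part
$$\frac Kn\big(\pi\rho_{sc}(E)+o(1)+O(y)\big).$$
For $y$ of order one, the required bounds are immediate. Since $K$ is a fixed power of $K_0$, all hypotheses of Theorem 2.2 hold.

The subordination point of the free convolution has height comparable to $\hat t=o(1)$, and its real part is displaced by $O(\hat t\log n)$. The same display therefore gives $n\rho_{fc}=(1+o(1))K\rho_{sc}(E)$ at the energies concerned. This identifies the scaling. ∎

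*Proof of Theorem 1.4 (2) and (3).* Up to a negligible remainder, divide $I$ into intervals $I_j$ of length $w$ with centers $E_j$. The matrix $H'$ associated with $E_j$ is $H-s_j$, where $s_j=\sqrt t\,\mathbf c(E_j+i\eta_*)\cdot g$. By (5.1), with overwhelming probability,
$$|s_j|\le\ell\sqrt t=o(|I|),\qquad|s_{j+1}-s_j|\le\ell\sqrt{t/N}=o(w).$$
Thus the intervals $I_j+s_j$ tile $I$ up to gaps and overlaps of total length $o(|I|)$. By Proposition 5.1, the random measure $\mu_N=|I|^{-1}\int_I\delta_{\Xi_E}\,dE$ satisfies $\mathbb E\mu_N\to\mathrm{Sine}_\beta$.

In particular, the $\mu_N$ are tight. Translating $\Xi_E$ by a fixed amount corresponds to changing $E$ by $O(1/N)$, with Jacobian and dilation factor $1+o(1)$. Hence every subsequential limit $\mu$ is almost surely translation invariant, and $\mathbb E\mu=\mathrm{Sine}_\beta$.

The process $\mathrm{Sine}_\beta$ is ergodic, since its truncated correlation functions decay. It is therefore extremal among translation invariant laws, so $\mu=\mathrm{Sine}_\beta$ almost surely. This proves the first claim of (2).

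For the gaps, take $\Phi=f(\mathsf g)/\mathsf g$, where $f\in C_c(0,\infty)$ and $\mathsf g$ is the length of the gap containing the origin. This function is bounded and almost surely continuous. Apply the convergence on subintervals where $\rho_{sc}$ is nearly constant, and count the eigenvalues by part (1).

For (3), take $I=[E,E+N^{-1/3}]$, enlarging $U$ if necessary. For $x\in I$, the laws of $(E/x)H$ and $H$ are at total variation distance $O(\sqrt m\,N^{-1/3})=o(1)$. The process of $(E/x)H$ at $E$ is the process of $H$ at $x$, dilated by $1+o(1)$. So the convergence of $\mathbb E\mu_N$ implies convergence at $E$. ∎

## Appendix A. Proof of Corollary 1.5

Suppose that $A_a=m^{-1/2}P_a$, where the $P_a$ are Hermitian unitaries with $P_aP_{a'}=\epsilon_{aa'}P_{a'}P_a$ and $\epsilon_{aa'}=\pm1$. Conjugating by $\operatorname{diag}(P_a)$ shows that $\chi=\|\epsilon\|/m$.

For a Pauli or Majorana string $Z$, let $\hat s(Z)$ be the average of its commutation signs with the $P_a$. These numbers are the eigenvalues of $S^-$. Bounding $\|\epsilon^2\|$ by its row sums gives
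$$\chi^2\le\max_a\frac1m\sum_{a'}|\hat s(P_aP_{a'})|.\tag{A.1}$$

*Part (1).* By Hoeffding's inequality, with probability tending to one, $|\hat s(Z)|\le3\sqrt{n/m}$ for all nontrivial strings $Z$. By Fourier inversion, no string then has frequency above $4^{-n}+3\sqrt{n/m}$ among the $P_a$. So (A.1) gives $\chi^2\le4^{-n}+6\sqrt{n/m}$.

In the Bell basis, each eigenvalue of $S^+$ is an average of independent signs with mean $\pm2^{-n}$. Hoeffding's inequality applies again, and we may take $\delta=1/2$.

*Part (2).* For $K\subset[n]$, let $s(K)=\mathbb E(-1)^{|J\cap K|}$, with $J$ a uniform $q$-subset. Take $k$ disjoint pairs, each with one element in $K$ and one outside. On the event that $J$ splits some pair, exchanging the two elements of the first split pair reverses the sign. Hence $|s(K)|\le\mathbb P(\text{no pair is split})$.

With $k=1$, this gives $|s(K)|\le1-2/n$ for $K\ne\emptyset,[n]$. With $k=\min(|K|,n-|K|)$, comparison with independent Bernoulli$(q/n)$ coordinates gives $|s(K)|\le(n+1)e^{-kq/n}$.

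For a fixed $q$-subset $J'$, the set $K=J\triangle J'$ has $k\ge q/2$ except with probability $2e^{-q/32}$, by Hoeffding's inequality for sampling without replacement. Thus
$$\mathbb E|s(J\triangle J')|\le(n+1)e^{-q^2/2n}+2e^{-q/32}.$$
The empirical averages over the $J_a$ are within $O(\sqrt{n/m})$ of these expectations, uniformly in $K$ and $J'$. By (A.1), $\chi$ is below any prescribed power of $1/n$ if $C$ is large. Also $S^-$ has gap at least $1/n$.

Write $\psi_J=\prod_{j\in J}\psi_j$. The map $J\mapsto\psi_J\otimes\psi_J$ is a representation of the even subsets under symmetric difference. On the parity sector it sends $[n]$ to $(-1)^{n/2}$. Hence the eigenvalues of $S^+$ are among the numbers
$$(-1)^{q/2}\,m^{-1}\sum_a(-1)^{|J_a\cap K|},\qquad|K|\equiv n/2\pmod 2.$$
These are at most $1-1/n$ unless $4$ divides both $q$ and $n$. If $4\mid q$ and $8\mid n$, the $\psi_j$ can be chosen real symmetric. The coefficients and the parity operator are then real, so $\beta=1$.

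*Part (3).* Let $d_0$ be the dimension of the $X_{ik}$. The crossing norm is multiplicative under tensor products of families. It equals $1/d_0$ for the GUE and is at most $1$ for the spin operators, so $\chi\le1/d_0$.

For the GUE, $S^+$ is the flip divided by $d_0$, and $S^-=P^-$. Therefore the full model has $\|S^+\|\le1/d_0$. The nonzero eigenvalues of its $S^-$ are among the numbers $1-4k/(3n)$, indexed by the Pauli strings of weight $k$. So the model has class $2$ and gap at least $1/n$. ∎
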